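\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\def\zz{\mathbf{Z}}
\def\qq{\mathbf{Q}}
\def\calc{\mathcal{C}}
\def\cala{\mathcal{A}}

\title{A classical splitting of the concordance group\\ of algebraically slice knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A count of nonzero Fourier coefficients turns Casson--Gordon signatures into an integer-valued concordance homomorphism. This proves, without Floer homology, Khovanov homology or gauge theory, Livingston's theorem that the group of algebraically slice knots has an infinite cyclic summand. The same proof works in the topological category.
\end{abstract}

Write $\calc$ for the smooth concordance group of knots in $S^3$ and $\cala$ for the subgroup of algebraically slice knots, those whose Seifert form vanishes on a summand of half rank~\cite{le}. Casson and Gordon~\cite{cg} introduced signatures showing that $\cala\ne0$, and Jiang~\cite{j} used them to show that $\cala$ has infinite rank. Livingston~\cite{l1} proved the theorem below by evaluating the Ozsv\'ath--Szab\'o homomorphism $\tau$~\cite{os} on $\cala$. The shortest later proofs evaluate $\tau$, Rasmussen's $s$~\cite{r} or the Manolescu--Owens invariant on a knot of Alexander polynomial one~\cite{l2,sh,mo}. In all of these the hard step, the existence of a suitable homomorphism, is imported from Heegaard Floer or Khovanov homology. Here we construct the homomorphism by two short arguments about finite abelian groups. We quote only the basic properties of Casson--Gordon signatures, which are not themselves concordance invariants.

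The setting is due to Gilmer~\cite{g1,g2}, who considered Witt classes of forms carrying Casson--Gordon invariants, and the reduction step is the usual one from Witt theory. Livingston and Naik~\cite{ln1} used these signatures at primes congruent to $3$ modulo $4$ to detect knots of infinite order. The step we have not found in earlier work is the count of Fourier coefficients in Claim~B.

\begin{theorem}
There is an infinite cyclic direct summand of $\cala$. Consequently $\cala$ is not divisible.
\end{theorem}

\begin{proof}
We construct a homomorphism $\nu\colon\calc\to\zz$ that is nonzero on $\cala$. This suffices: the surjection $\cala\to\nu(\cala)\cong\zz$ splits, and $\zz$ is not a quotient of a divisible group.

Fix a prime $p=2l+1\equiv3\pmod 4$; the choice $p=3$ will do. For a knot $K$, let $H_K$ be the $p$--primary part of the first homology of its double branched cover, with its nonsingular linking form $x\cdot y\in\qq/\zz$. For $x\in H_K$, let $f_K(x)\in\qq$ be the Casson--Gordon signature of the character $\chi$ given by linking with $x$, written $\sigma_1\tau(K,\chi)$ in~\cite{cg}. We use three standard facts.\footnote{Facts (1) and (2) are collected in \cite[Section~2]{ln2}, and (3) is a case of the formula recorded in \cite[Theorem~4.4(b)]{k}. The refined slicing obstruction of \cite{g1,g2}, whose proof has a known gap \cite[Section~2]{k}, is not used.}
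\begin{enumerate}
\item[(1)] If $K$ is slice, then $f_K$ vanishes on a subgroup $M\subset H_K$ with $M=M^\perp$~\cite{cg}.
\item[(2)] $H_{K\#J}$ is the orthogonal sum of $H_K$ and $H_J$, and $f_{K\#J}(x,y)=f_K(x)+f_J(y)$. Also $f_K(0)=0$~\cite{g1,lit}.
\item[(3)] Suppose $K$ bounds a genus one surface with Seifert matrix
$V=\left(\begin{smallmatrix}0&l+1\\ l&-1\end{smallmatrix}\right)$,
the first basis element being represented by a simple closed curve $J$. Then $f_K(x)=2\sigma_{l/p}(J)$ for some $x$ of order $p$, where $\sigma_r$ is the Levine--Tristram signature at $e^{2\pi ir}$~\cite{g1}.
\end{enumerate}

By a \emph{triple} $X=(H,\cdot,f)$ we mean a finite abelian group with a nonsingular symmetric $\qq/\zz$--valued bilinear form and an arbitrary function $f\colon H\to\qq$. Triples are added as in~(2), and a triple is \emph{null} if it satisfies the conclusion of~(1). Recall that $N^{\perp\perp}=N$ for every subgroup $N\subset H$, so that $\perp$ exchanges sums and intersections.

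Call a subgroup $N$ \emph{removable} if $N\subset N^\perp$ and $f(x+n)=f(x)$ for all $x\in N^\perp$ and $n\in N$. The form and the function then descend to make $N^\perp/N$ a triple, which is smaller than $H$ unless $N=0$. After finitely many such removals we reach a \emph{reduced} triple, one with no nonzero removable subgroup.

\medskip\noindent\textbf{Claim A.}
\emph{A null sum of triples remains null after a removal in one summand.}

\smallskip
A removable subgroup $N$ of a summand is removable in the sum, with the same effect, so we may assume there is only one summand. Let $f$ vanish on $M=M^\perp$ and put $L=(M\cap N^\perp)+N$. Then $f$ vanishes on $L$ because $N$ is removable, and $L^\perp=(M+N)\cap N^\perp=L$. Thus $L/N$ shows that $N^\perp/N$ is null, proving the claim.

\medskip
Define $\epsilon\colon\qq/\zz\to\{0,\pm1\}$ by letting $\epsilon(a/p^2)$ be the Legendre symbol $\bigl(\frac ap\bigr)$ for $a\in\zz$, and $\epsilon=0$ elsewhere. Since $p\equiv3\pmod4$, we have $\epsilon(-q)=-\epsilon(q)$. The function of a triple $X$ has a unique Fourier expansion
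\[
f(x)=\sum_{s\in S}c_s\,e^{2\pi i\,s\cdot x},\qquad S\subset H,\quad c_s\in\mathbf{C}\setminus\{0\},
\]
and we set
\[
\nu(X)=\sum_{s\in S}\epsilon(s\cdot s).
\]

\noindent\textbf{Claim B.}
\emph{If the sum of three reduced triples $X_j=(H_j,\cdot,f_j)$ is null, then $\nu(X_1)+\nu(X_2)+\nu(X_3)=0$.}

\smallskip
Let the function $f$ of the sum vanish on $M=M^\perp\subset H_1\oplus H_2\oplus H_3$. We first show that $N=M\cap H_j$ is zero. Let $P$ be the projection of $M$ to $H_j$. An element of $H_j$ is orthogonal to $P$ exactly when it lies in $M^\perp=M$. So within $H_j$ we have $P^\perp=N$, and hence $N^\perp=P\supset N$. If $x\in P$ is the projection of $m\in M$ and $n\in N$, then
\[
f_j(x+n)-f_j(x)=f(m+n)-f(m)=0.
\]
Thus $N$ is removable in the reduced triple $X_j$, and $N=0$.

Now let $S$ be the disjoint union of the sets $S_j\subset H_j$ in the three Fourier expansions, so that
\[
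\sum_{s\in S}c_s\,e^{2\pi i\,s\cdot m}=0\qquad\text{for all }m\in M.
\]
Group the members of $S$ into classes according to the character they define on $M$; then $s$ and $t$ are in the same class exactly when $s-t\in M^\perp=M$. Distinct characters are linearly independent, so no class has just one member. Since $M\cap H_j=0$, the members of a class come from different summands, and are therefore mutually orthogonal. This leaves two possibilities. For a class $\{s,t\}$,
\[
s\cdot s+t\cdot t=(s-t)\cdot(s-t)=0.
\]
For a class $\{s,t,u\}$,
\[
s\cdot s=(s-t)\cdot(s-u)=0,
\]
and likewise $t\cdot t=u\cdot u=0$. As $\epsilon$ is odd, each class contributes zero to $\sum_{s\in S}\epsilon(s\cdot s)$. This proves the claim.

\medskip
For each knot $K$, choose a reduced triple $X$ obtained from $(H_K,\cdot,f_K)$ by removals, and put $\nu(K)=\nu(X)$. By (1), (2) and the two claims,
\[
\nu(K_1)+\nu(K_2)+\nu(K_3)=0\qquad\text{whenever }K_1\#K_2\#K_3\text{ is slice}.
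\]
The unknot has $\nu=0$. Taking it for $K_3$ gives $\nu(K)=-\nu(-J)=\nu(J)$ whenever $K$ and $J$ are concordant. Taking $K_3=-(K_1\#K_2)$ then gives additivity. So $\nu$ is a homomorphism $\calc\to\zz$.

Finally, let $K$ bound a disk with two bands having the Seifert matrix $V$ of~(3), with the core $J$ of the first band tied in a trefoil. The zero entry of $V$ makes $K$ algebraically slice. The matrix
$V+V^t=\left(\begin{smallmatrix}0&p\\ p&-2\end{smallmatrix}\right)$
presents $H=H_K\cong\zz/p^2$. The only nonzero subgroup on which the linking form vanishes is $pH$. The trefoil has $\sigma_r=\pm2$ for $1/6<r<5/6$, so by (2) and (3) the function $f_K$ is not constant on $pH$. It follows that the triple of $K$ is already reduced. It also follows that its set $S$ contains a generator of $H$, since elements of $pH$ define characters that are constant on $pH$. Now $\epsilon(s\cdot s)=0$ for $s\in pH$, while $\epsilon(s\cdot s)$ has one and the same value $\pm1$ for all generators $s$, because their self-linkings differ by squares of units. Hence $\nu(K)\ne0$.
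\end{proof}

\noindent\textbf{Addendum}\quad
Fact~(1) holds for locally flat slice disks as well, by~\cite{fq}. So the proof also establishes Theorem~1 for the topological concordance group of algebraically slice knots, on which $\tau$ and $s$ are not defined. For the same reason $\nu$ does not detect the topologically slice examples of~\cite{l2,sh,mo}.

One may also vary the prime, as in~\cite{j}. The homomorphism $\nu=\nu_p$ vanishes on knots of determinant prime to $p$, and we found an algebraically slice knot of determinant $p^2$ on which it is nonzero. The $\nu_p$ therefore map $\cala$ onto a subgroup of infinite rank in $\bigoplus_p\zz$. That subgroup is free, so in either category $\cala$ has a summand isomorphic to $\zz^\infty$. In the smooth category such a summand was already known from knot Floer homology~\cite{oss}.

\end{document}
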